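\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\n}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\grad}{\nabla}
\newcommand{\dell}{\partial}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cmin}{c_{\min}}
\newcommand{\FT}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\ball}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Fast solitary waves and waveless ships]
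{Nonexistence of fast solitary waves and waveless ships in deep water with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady three-dimensional gravity-capillary flows in infinite depth whose free surface and velocity potential are $O(\abs\bx^{-1-\varepsilon})$. We prove that the dipole moment of such a flow vanishes whenever its speed exceeds the least phase speed $\cmin$ of linear waves. Together with an identity expressing the dipole moment through the kinetic energy and the displaced volume, this has two consequences for the fully nonlinear problem. No solitary wave travels faster than $\cmin$, and no body supported by the water can travel faster than $\cmin$ without making waves. There are no smallness or symmetry assumptions.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns disturbances moving with constant speed $c$ through a three-dimensional ideal fluid of infinite depth. The flow is irrotational, and the free surface is acted on by gravity $g>0$ and surface tension $\sigma>0$. Linear waves on such a surface have phase speeds no smaller than
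\[
  \cmin=(4g\sigma)^{1/4},
\]
about $23$\,cm/s for water. When $c>\cmin$ some of them keep pace with the disturbance, and one expects a wake. We ask whether the wake can be absent. This question contains two classical problems.

The first is to find the possible speeds of \emph{solitary waves}. Fully localized waves with $c<\cmin$ were found formally and numerically in \cite{ka,pvc}, and Buffoni, Groves and Wahl\'en \cite{bgw} constructed them for $c$ slightly below $\cmin$. The known nonexistence results do not exclude faster ones. Without surface tension, Craig \cite{craig} ruled out waves of one sign, and Lokharu and Nilsson \cite{ln} have recently removed the sign condition by means of an anisotropic integral identity. In two dimensions there are no deep-water solitary waves if either $g$ or $\sigma$ vanishes \cite{hur,it}. The problem of determining the admissible speeds when waves do exist is raised in \cite{iptt}; for two-dimensional gravity waves in finite depth see \cite{klw}.

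The second is the problem of the \emph{waveless ship}. Krein showed that in Michell's linearized thin-ship theory a floating hull of finite size always has positive wave resistance; see \cite{kostyukov,wehausen}. The onset of resistance at $\cmin$ in the linear theory with surface tension is described in \cite{rdg}. For the nonlinear equations the question has been studied mainly in two dimensions, numerically and by exponential asymptotics \cite{tcv}. We know of no rigorous nonlinear version of Krein's theorem.

In this paper we settle both problems for $\sigma>0$ and all $c>\cmin$, assuming that the disturbance is $O(\abs\bx^{-1-\varepsilon})$. For a free surface with power-law decay this is exactly the condition for finite potential energy. We show that there are no nontrivial solitary waves (Corollary~\ref{cor:solitary}). We also show that the net vertical force of the water on a waveless body points \emph{downward} (Corollary~\ref{cor:ship}), so that such a body cannot be supported by the water.

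The strategy comes from Wheeler \cite{wheeler}. He proved that a deep-water solitary wave looks like a dipole at infinity, and that the component of the dipole moment along the direction of motion is a nonzero multiple of the kinetic energy. To rule out a flow it is therefore enough to show that its dipole moment vanishes, and our main theorem does this for $c>\cmin$. A related argument was used by Gravejat \cite{gravejat} for supersonic Gross--Pitaevskii waves. There the resonant wave vectors accumulate at $k=0$, which is where the dipole moment is read off. Here they form two ovals far from the origin. The ovals are, however, joined to the origin by an arc of \emph{complex} resonant wave vectors, and we transport the absence of waves along this arc by analytic continuation. For linear equations with compactly supported forcing this is the mechanism behind Rellich-type theorems \cite{hormander}. The difficulty is that our nonlinear terms decay only algebraically, so that the analyticity has to be extracted from the equations.

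Section~\ref{sec:results} contains the statements. Theorem~\ref{thm:dipole}, on the vanishing of the dipole moment, is proved in Section~\ref{sec:dipole}, with two technical lemmas postponed to Appendix~\ref{sec:appendix}. In Section~\ref{sec:identities} we extend Wheeler's identity to our setting and deduce the corollaries.

\section{Results}\label{sec:results}

We write $\bx=(x,y,z)=(X,z)$, with $z$ vertical and the motion in the positive $x$-direction. The fluid occupies a Lipschitz domain $\Omega$ with outward normal $N$. Outside some ball $\ball$ it coincides with $\{z<\eta(X)\}$, where $\eta\in C^2(\R^2)$. Inside $\ball$ the surface may overhang and solid bodies may be present. The velocity relative to the fluid at infinity is $\grad\varphi$, where $\varphi$ is $H^1$ on bounded subsets of $\Omega$ and $C^2$ up to the boundary outside $\ball$. In terms of the pressure $P=c\varphi_x-\frac12\abs{\grad\varphi}^2-gz$, the equations are
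\begin{subequations}\label{eqn:ww}
\begin{alignat}{2}
  \label{eqn:laplace}\Delta\varphi&=0&\quad&\text{in }\Omega,\\
  \label{eqn:kinematic}\grad\varphi\cdot N&=cN_1&&\text{on }\dell\Omega,\\
  \label{eqn:dynamic}P&=\sigma\grad\cdot N&&\text{on }\dell\Omega\setminus\ball,
\end{alignat}
\end{subequations}
the first two being understood in the usual weak sense. We assume that, for some $\varepsilon>0$,
\begin{equation}\label{eqn:decay}
  \eta=O(\abs X^{-1-\varepsilon}),\qquad
  \varphi=O(\abs\bx^{-1-\varepsilon}),\qquad
  \grad\eta,\ \grad\varphi=O(1)
\end{equation}
at infinity. For comparison, a linear wake decays like $\abs X^{-1/2}$. The three-dimensional solitary waves considered in \cite{wheeler} satisfy \eqref{eqn:decay}, by Theorem~1 of that paper.

Fix a smooth function $\chi$ which vanishes near $\overline\ball$ and equals $1$ outside a larger ball, and put $\psi(X)=(\chi\varphi)(X,\eta(X))$. The Fourier transform is $\hat f(k)=\FT f(k)=\int e^{-ik\cdot X}f\,dX$.

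\begin{theorem}\label{thm:dipole}
Let $g,\sigma,c>0$ and suppose that \eqref{eqn:ww} and \eqref{eqn:decay} hold. Then there is a dipole moment $p\in\R^2$ such that
\begin{equation}\label{eqn:dipole}
  \hat\psi(k)=-2\pi i\,\frac{p\cdot k}{\abs k}+\mathrm{const}+o(1)\quad\text{as }k\to0.
\end{equation}
If $c>\cmin$, then $p=0$.
\end{theorem}

The first term in \eqref{eqn:dipole} is the transform of $p\cdot X/\abs X^3$, so $p$ agrees with the dipole moment in \cite{wheeler}. The substance of the theorem is its last sentence.

\begin{theorem}\label{thm:energy}
In the setting of Theorem~\ref{thm:dipole}, and for any $c>0$, the displaced volume
\[
  D=\lim_{R\to\infty}\int_{\abs X<R}(\one_{z<0}-\one_\Omega)\,d\bx
\]
exists, and
\begin{equation}\label{eqn:energy}
  \int_\Omega\abs{\grad\varphi}^2\,d\bx+c^2D=-2\pi c\,p_1.
\end{equation}
\end{theorem}

For solitary waves $D=0$ and \eqref{eqn:energy} is Wheeler's identity. For a body in an unbounded fluid the corresponding formula is due to Taylor \cite{taylor}.

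We call a flow \emph{trivial} if $\Omega=\{z<0\}$ and $\varphi\equiv0$.

\begin{corollary}\label{cor:solitary}
In the setting of Theorem~\ref{thm:dipole}, suppose that $\dell\Omega$ is $C^2$, that $\varphi\in C^1(\overline\Omega)$, and that \eqref{eqn:dynamic} holds on all of $\dell\Omega$. Then either $c\le\cmin$ or the flow is trivial.
\end{corollary}

For a ship or a submerged body, $\dell\Omega$ is the union of a bounded wetted hull $\Sigma$ and a free surface $S$. We take $S$ to be a $C^2$ surface whose boundary, the waterline, is compact and possibly empty, and we denote its outward conormal by $N^S$. The upward force on the body, including buoyancy and the pull of the surface, is
\[
  W=\int_\Sigma PN_3\,dS-\sigma\int_{\dell S}N^S_3\,ds.
\]

\begin{corollary}\label{cor:ship}
In the setting of Theorem~\ref{thm:dipole}, suppose that $\dell\Omega=S\cup\Sigma$ as above, that $\varphi\in C^1(\overline\Omega)$, and that \eqref{eqn:dynamic} holds on all of $S$. If $c>\cmin$, then
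\[
  W=-\frac g{c^2}\int_\Omega\abs{\grad\varphi}^2\,d\bx .
\]
In particular, either $W<0$ or the flow is trivial.
\end{corollary}

If the water carries the body, then $W$ is its weight and is positive. Thus no such body, whatever its shape, admits a flow satisfying \eqref{eqn:decay}. We do not treat the borderline speed $c=\cmin$. Nor do we treat bodies when $\sigma=0$, in which case the resonant set is unbounded.

\section{Proof of Theorem~\ref{thm:dipole}}\label{sec:dipole}

Elliptic estimates on unit balls, applied alternately to \eqref{eqn:dynamic} and to the Neumann problem for $\varphi$, show that $\eta$ and $\varphi$ are smooth with bounded derivatives of all orders outside a ball. We enlarge $\ball$, redefine $\eta$ inside it so that it is smooth, and decrease $\varepsilon$. By interpolation, all derivatives of $\eta$ and $\varphi$ are then $O(\abs\bx^{-1-\varepsilon})$. Testing \eqref{eqn:laplace}--\eqref{eqn:kinematic} against cutoffs of $\varphi$ gives
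\begin{equation}\label{eqn:green}
  \int_\Omega\abs{\grad\varphi}^2\,d\bx=c\int_{\dell\Omega}\varphi N_1\,dS<\infty.
\end{equation}

On the cone $\cC=\{k=\xi+ib\in\C^2:\abs b<\abs\xi\}$ we define the holomorphic functions
\[
  \kappa=\sqrt{k\cdot k},\qquad
  m=\kappa(g+\sigma\kappa^2)-c^2k_1^2,\qquad
  \nu=\frac{ck_1}{\sqrt\kappa\sqrt{g+\sigma\kappa^2}},\qquad
  \zeta=(-ik,\kappa).
\]
On each \emph{subcone} $\abs b\le\delta\abs\xi$, $\delta<1$, both $\re\kappa$ and $\abs\kappa$ are comparable to $\abs\xi$, and $\abs\nu^2\lesssim\min(\abs\xi,\abs\xi^{-1})$. The zeros of $m$ are the points where $\nu^2=1$. In polar coordinates the real zeros are given by $c^2\cos^2\theta=g/\kappa+\sigma\kappa$. For $c>\cmin$ they form a set $Z=\mathcal O\cup(-\mathcal O)$, where $\mathcal O=\{\nu=1\}$ is an analytic Jordan curve on which $\grad\nu\ne0$.

We use two forms of the equations. The first involves only the surface and is suited to low frequencies. It is a variant of the nonlocal relation of Ablowitz, Fokas and Musslimani \cite{afm}. Set
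\[
  B=g\eta-\sigma\Delta\eta-c\psi_x .
\]
Where $\chi=1$, the kinematic condition gives $\varphi_z=(\grad\eta\cdot\grad\psi-c\eta_x)/(1+\abs{\grad\eta}^2)$ and $\grad_X\varphi=\grad\psi-\varphi_z\grad\eta$ on the surface. So \eqref{eqn:dynamic} says that, up to a term in $C_c^\infty$, $B$ is a real-analytic function of $(\grad\eta,\grad^2\eta,\grad\psi)$ which vanishes to second order at the origin.

Next, apply Green's identity to $\varphi$ and the harmonic function $e^{\zeta\cdot\bx}$, with $k$ real. This is legitimate after integration against a test function in $k\ne0$, which makes the latter decay rapidly in $\Omega$. With $E=(e^{\kappa\eta}-1)/\kappa$, the two sides of the identity are
\begin{align*}
  c\int_{\dell\Omega}N_1e^{\zeta\cdot\bx}\,dS
  &=-ick_1\Big(\FT E+\int(\one_\Omega-\one_{z<\eta})e^{\zeta\cdot\bx}\,d\bx\Big),\\
  \int_{\dell\Omega}\varphi\,\zeta\cdot Ne^{\zeta\cdot\bx}\,dS
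  &=\kappa\hat\psi-ik\cdot\FT(E\grad\psi)+\int_{\dell\Omega}(1-\chi)\varphi\,\zeta\cdot Ne^{\zeta\cdot\bx}\,dS,
\end{align*}
where in the second line we integrated by parts in $X$. Hence $\kappa\hat\psi=-ick_1\hat\eta+\zeta\cdot A$, with
\begin{equation}\label{eqn:A}
\begin{aligned}
  A(k)={}&c\Big(\FT(E-\eta)+\int(\one_\Omega-\one_{z<\eta})e^{\zeta\cdot\bx}\,d\bx\Big)e_1\\
  &-\big(\FT(E\grad\psi),0\big)-\int_{\dell\Omega}(1-\chi)\varphi e^{\zeta\cdot\bx}N\,dS.
\end{aligned}
\end{equation}
Together with the definition of $B$, this yields
\begin{equation}\label{eqn:surface}
  m\hat\eta=ick_1\,\zeta\cdot A+\kappa\hat B,\qquad
  m\hat\psi=(g+\sigma\kappa^2)\,\zeta\cdot A-ick_1\hat B.
\end{equation}
The functions $A$ and $\hat B$ are continuous on $\R^2$ and real at $k=0$. Thus \eqref{eqn:dipole} holds with
\begin{equation}\label{eqn:p}
  2\pi p=\Big(A_1(0)+\frac cg\hat B(0),\ A_2(0)\Big).
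\end{equation}

For the rest of this section $c>\cmin$. The second form of the equations retains the interior velocity and loses no derivatives. It is derived in the appendix.

\begin{lemma}\label{lem:system}
There is a Hilbert-space-valued function $U$ on $\R^2$, whose components include $\eta,\grad\eta,\grad^2\eta,\grad\psi$, such that
\begin{equation}\label{eqn:system}
  (1-\nu^2)\hat U=M\hat n,\qquad n=\cN(U)+f.
\end{equation}
Here $f\in C_c^\infty$, the pointwise map $\cN$ is given near $0$ by a convergent power series without constant or linear terms, and the operator-valued function $M(k)$ is holomorphic on $\cC$ and bounded on subcones. Moreover $\jb X^s\dell^\alpha U\in L^2$ for all $s<1$ and all $\alpha$, and $M\hat n=0$ on $Z$.
\end{lemma}

For a function $F$ on a complex domain, let $F^\sharp(\xi)$ be the supremum of $\abs F$ over the points of the domain with real part $\xi$. Products will be controlled by the next lemma, also proved in the appendix.

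\begin{lemma}\label{lem:conv}
Let $\cU=\{\xi+it\omega:\abs\omega=1,\ 0\le t<\varrho_\omega(\xi)\}\subset\C^d$. Suppose that each $\varrho_\omega$ is subadditive and $1$-Lipschitz on $\R^d$, and that $\varrho_\omega(\xi)/\min(\abs\xi,1)$ is bounded above and below and continuous in $\omega$, uniformly in $\xi$. If $F,G$ are bounded and holomorphic on $\cU$ with $F^\sharp,G^\sharp\in L^2$, then $F*G$ extends holomorphically to $\cU$. At $k=\xi+it\omega$ it is the integral of $F(k')G(k-k')\,dk'$ over the contour
\begin{equation}\label{eqn:contour}
  k'=\xi'+it\omega\,\frac{\varrho_\omega(\xi')}{\varrho_\omega(\xi')+\varrho_\omega(\xi-\xi')},\qquad\xi'\in\R^d,
\end{equation}
on which $\abs{dk'}\le2\,d\xi'$. In particular $(F*G)^\sharp\le2F^\sharp*G^\sharp$.
\end{lemma}

Our first task is to continue $\hat U$ a short distance off the real plane. Let $U_R=\chi_0(X/R)U$, where $\chi_0$ is smooth, vanishes for $\abs X\le1$, and equals $1$ for $\abs X\ge2$.

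\begin{lemma}\label{lem:thin}
For every $\theta>0$ there are $R,a>0$ such that $\hat U_R$, $\hat U$ and $\hat n$ extend holomorphically to $\{\abs b<\frac12\min(\abs\xi,a)\}$ and are $O(\jb\xi^{-10})$ there, and $\n{\jb\xi^{10}\hat U_R^\sharp}_{L^2}\le\theta$.
\end{lemma}

\begin{proof}
We construct a left inverse $Q$ of multiplication by $1-\nu^2$ which acts both on functions on $\R^2$ and on holomorphic functions, without shrinking their domain. We then recover $\hat U_R$ by iteration.

\emph{Step 1: the domain.} Let $\mathcal O$ have length $2\pi L$ and unit tangent $\mathbf t$, and write $F^*(k)=\overline{F(\bar k)}$. By polynomial approximation there is a function $\Pi$, equal to a polynomial times $e^{-k\cdot k}$, such that $\Pi\ne0$ and $\abs{L\grad\arg\Pi-\mathbf t}\le1/100$ on $\mathcal O$. Put
\[
  \Theta=\frac{\Pi}{\sqrt{\Pi\Pi^*+(1-\nu)^2}},\qquad H(\xi,b)=L\log\abs{\Theta(\xi+ib)} .
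\]
The function $\Theta$ is holomorphic for $\abs b<\abs\xi/2$ with $\abs b$ small. It maps $\mathcal O$ diffeomorphically onto the unit circle, and $\Theta\Theta^*=1+O(\abs{1-\nu}^2)$ near $\mathcal O$. For $\xi$ away from $\mathcal O$ and $b$ small, $H$ is bounded above by a negative constant. Near $\mathcal O$,
\begin{equation}\label{eqn:H}
  H(\xi,b)=H(\xi,0)-L\,b\cdot\grad\arg\Pi(\xi)+O(\abs b^2),\qquad
  -H(\xi,0)\asymp\dist(\xi,\mathcal O)^2 .
\end{equation}
For small $a>0$ define
\[
  \cU_a=\big\{\xi+ib:\abs b<\min(\abs\xi/2,\,3a/2),\ \ H(\pm\xi,\pm b)<a\text{ for all signs}\big\}.
\]
If $H(\xi,t\omega)=a$ with $\abs\omega=1$ and $0\le t\le3a/2$, then \eqref{eqn:H} gives $\dist(\xi,\mathcal O)=O(\sqrt a)$, $t\ge0.9a$, $\dell_tH\ge1/2$ and $\grad_\xi H=O(\sqrt a)$. So $\cU_a$ has the form in Lemma~\ref{lem:conv} with $\varrho_\omega=\min(\abs\xi/2,\,l_\omega(\xi))$, where $0.9a\le l_\omega\le1.5a$ and $l_\omega$ has Lipschitz constant $O(\sqrt a)$. The inequality $\varrho_\omega(\xi'+\xi'')\le\varrho_\omega(\xi')+\varrho_\omega(\xi'')$ follows from the Lipschitz bound $1/2$ if one of the terms on the right is given by the first entry of the minimum. Otherwise the right side is at least $1.8a$, and the inequality is again true. With $\n F_a=\n{\jb\xi^{10}F^\sharp}_{L^2}$, Lemma~\ref{lem:conv} therefore gives
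\begin{equation}\label{eqn:alg}
  \n{F*G}_a+\sup\jb\xi^{10}(F*G)^\sharp\lesssim\n F_a\n G_a,
\end{equation}
uniformly in $a$.

By \eqref{eqn:H}, the set $\cU_a\cap\{\nu=1\}$ lies in $\abs b\le1.1a$, and $\Theta$ maps it biholomorphically onto the full annulus $e^{-a/L}<\abs w<e^{a/L}$. The set $\cU_a\cap\{\nu=-1\}$ is its negative.

\emph{Step 2: the left inverse.} Suppose that $F$ is H\"older continuous near $Z$. Define $F_\pm$ on the unit circle by $F_\pm(\Theta(\pm\xi))=F(\xi)$ for $\xi\in\pm\mathcal O$. Split $F_\pm=F_\pm^{\rm in}+F_\pm^{\rm out}$ into its nonnegative and negative Fourier modes, extended holomorphically to the inside and outside of the circle. Put
\[
  \mathcal EF=\nu^{24}\sum_\pm\frac{1\pm\nu}2\Big(F_\pm^{\rm in}\big(\Theta(\pm k)\big)+F_\pm^{\rm out}\big(1/\Theta^*(\pm k)\big)\Big),\qquad
  QF=\frac{F-\mathcal EF}{1-\nu^2}.
\]
Then $\mathcal EF=F$ on $Z$, and $\mathcal EF=0$ if $F$ vanishes on $Z$. In particular $\hat U=Q(M\hat n)$. The splitting is bounded on $C^{3/5}$ by Privalov's theorem, so $QF=O(\dist(\xi,Z)^{-2/5})$ near $Z$ when $F\in C^{3/5}$. It follows that
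\begin{equation}\label{eqn:Qreal}
  \n{\jb\xi^{10}Q(M\hat v)}_{L^2(\R^2)}\lesssim\n v_{H^{10}}+\n{\jb X^{3/5}v}_{L^1}.
\end{equation}

We claim that if $F$ is bounded and holomorphic on $\cU_a$, then so is $QF$, and
\begin{equation}\label{eqn:Qcomplex}
  (QF)^\sharp\lesssim F^\sharp+\jb\xi^{-12}\Big(1+\frac1{a+\dist(\xi,Z)}\Big)\log(1/a)\sup\abs F .
\end{equation}
The functions $F_\pm$ are now holomorphic on the annulus. Cauchy's formula bounds $F_\pm^{\rm in}$ on $\abs w\le1$, and $F_\pm^{\rm out}$ on $\abs w\ge1$, by $C\log(1/a)\sup\abs F$. Subtracting from $F_\pm$ extends these bounds to $\abs w<e^{a/L}$ and $\abs w>e^{-a/L}$ respectively. By the definition of $\cU_a$, the function $\mathcal EF$ is thus holomorphic on $\cU_a$ and bounded by $C\jb\xi^{-12}\log(1/a)\sup\abs F$. It equals $F$ where $\nu^2=1$, so $QF$ is holomorphic. This proves \eqref{eqn:Qcomplex} at points where $\abs{1\pm\nu}\ge c_0a$, for any fixed small $c_0$.

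Consider a point of $\cU_a$ where $\abs{1-\nu}<c_0a$, and where, say, $\abs\Theta\ge\abs{\Theta^*}$. In the local coordinates $(\Theta,\nu)$, take the disc through this point on which $\Theta$ is constant and $\abs{1-\nu}\le c_0a$. On this disc $\abs{\Theta^*}\le1+O(a^2)$ and $\abs b\le1.1a+O(c_0a)$, so it lies in $\cU_a$. The maximum principle gives the required bound. The other cases are symmetric, and the claim follows.

\emph{Step 3: the inhomogeneous term.} We have
\begin{equation}\label{eqn:fixed}
  \hat U_R=G_0+Q\big(M\FT\cN(U_R)\big),\qquad
  G_0:=Q\big(M\FT(n-\cN(U_R))\big)-\FT(U-U_R).
\end{equation}
Use Lemma~\ref{lem:system} with $s=0.95$. The functions $n-\cN(U_R)$ and $U-U_R$ are supported in $\abs X\le2R$, and each of their derivatives has $L^1$ norm $O(R^{0.05})$. By \eqref{eqn:Qcomplex}, $G_0$ is holomorphic on $\cU_{1/R}$. There it is $O(R^2\jb\xi^{-12})$, and it is $O(R^{0.05}\log R)$ near the origin. On the real plane, the first equation in \eqref{eqn:fixed} and \eqref{eqn:Qreal} give $\n{\jb\xi^{10}G_0}_{L^2}\lesssim R^{-0.95}$.

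Now set $a=R^{-1.1}$. For $\abs\xi\ge4/R$, the complex ball of radius $1/(2R)$ about $\xi$ lies in $\cU_{1/R}$. On the ball of radius $2a$, therefore, $G_0$ differs from its Taylor polynomial of degree $39$ by $O((aR)^{40}R^2\jb\xi^{-12})$. All norms on such polynomials being equivalent, we obtain on $\cU_a$
\[
  G_0^\sharp(\xi)\lesssim a^{-1}\n{G_0}_{L^2(\{\xi'\in\R^2:\abs{\xi'-\xi}<a\})}+R^{-2}\jb\xi^{-12}.
\]
Squaring and integrating, and using the supremum bound for $\abs\xi\le4/R$, we find $\n{G_0}_a\lesssim R^{-0.95}\log R$.

\emph{Step 4: iteration.} Let $U^j=\FT^{-1}G_j$ and $G_{j+1}=G_0+Q(M\FT\cN(U^j))$. By \eqref{eqn:alg} and \eqref{eqn:Qcomplex},
\[
  \n{G_{j+1}}_a\le\n{G_0}_a+Ca^{-1/2}\log(1/a)\n{G_j}_a^2 .
\]
For large $R$ it follows that all $G_j$ are holomorphic on $\cU_a$ with $\n{G_j}_a\le R^{-0.9}$. The same estimates show that $\jb\xi^{10}G_j^\sharp$ is bounded uniformly in $j$, and that $\abs{G_j}\lesssim R^{0.1}$ near the origin.

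With $t=\frac14\min(\abs\xi,a)$, Cauchy's estimate bounds $\abs{\grad G_j(\xi)}$ by $C/t$ times the mean of $G_j^\sharp$ over the disc of radius $t$ about $\xi$. Cut $G_j$ smoothly at $\abs\xi\sim a$, interpolate between $L^2$ and $H^1$ in the outer part, and do the same on each dyadic annulus of the inner part. This gives
\[
  \n{\jb X^{3/5}U^j}_{L^2}\lesssim\n{G_j}_{H^{3/5}}\lesssim a^{-3/5}R^{-0.9}+a^{2/5}R^{0.1}\lesssim R^{-0.2}.
\]
The same bound holds for $U_R$. Subtracting \eqref{eqn:fixed} and using \eqref{eqn:Qreal}, we conclude that
\[
  \n{U^{j+1}-U_R}_{H^{10}}\lesssim R^{-0.2}\n{U^j-U_R}_{H^{10}}.
\]
So $G_j\to\hat U_R$ on $\R^2$, and by Vitali's theorem $\hat U_R$ extends to $\cU_a$ with the same bounds as the $G_j$. Finally, $U-U_R$ and $n-\cN(U_R)$ belong to $C_c^\infty$, which gives the assertions about $\hat U$ and $\hat n$.
\end{proof}

From now on $\xi$ denotes the real part of the single variable $\lambda=k_1$, and $\tilde F(\lambda,y)$ is the Fourier transform of $F$ in $x$ alone. For real $\lambda\ne0$, let $\kappa_0(\lambda)$ be the positive root of $\kappa(g+\sigma\kappa^2)=c^2\lambda^2$. It extends holomorphically to a thin double sector about the real axis, in which the other two roots $-\kappa_0/2\pm i(g/\sigma+3\kappa_0^2/4)^{1/2}$ have negative real part. For $\lambda$ in this sector, $m$ can therefore vanish in $\cC$ only at
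\[
  k_2=\pm i\mu(\lambda),\qquad\mu=\sqrt{\lambda^2-\kappa_0^2},\quad\re\mu\ge0 .
\]
We have $\mu^2/\lambda^2=1-c^2\kappa_0/(g+\sigma\kappa_0^2)$. Because $c>\cmin$, there are $0<\lambda_-<\lambda_+$ such that, for real $\lambda$, this quantity is negative exactly when $\lambda_-<\abs\lambda<\lambda_+$. Its derivative with respect to $\kappa_0$ is negative for $\abs\lambda\le\lambda_-$ and positive for $\abs\lambda\ge\lambda_+$. We can thus fix $K$ so large that, with
\[
  r(\xi)=\abs\xi(1+\xi^2/K^2)^{-1/2},
\]
the following holds:
\begin{equation}\label{eqn:mono}
  \mu/r\text{ has no critical points in }(0,\lambda_-)\cup(\lambda_+,\infty).
\end{equation}
Note that $\mu/r$ decreases from $1$ to $0$ on the first interval, and that $r$ is increasing and strictly concave on $[0,\infty)$. The arc mentioned in the introduction is $\{(\xi,i\mu(\xi)):0<\xi<\lambda_-\}$. The next lemma continues $\hat U$ past all of it. For a weight $w(y)$ we write $[F]_w=\n{(wF,wF_y)}_{L^2(dy)}$.

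\begin{lemma}\label{lem:wide}
For every $\tau<1$, the function $\xi\mapsto[\tilde U(\xi,\cdot)]_{\exp(\tau r(\xi)y_+)}$ is bounded and integrable on $\R\setminus\{0\}$.
\end{lemma}

\begin{proof}
We raise the rate of decay in $y$ in small steps. Where the rate differs from $\re\mu$ we use the equation, and where it does not we use the maximum principle in $\lambda$.

Fix $\tau_1\in(\frac12,1)$. We take $\tau_0>0$ small and then $e>0$ small, and work on
\[
  \cD=\{\lambda=\xi+ie\beta r(\xi):\xi\ne0,\ \abs\beta<1\}.
\]
By Lemma~\ref{lem:thin} and Plancherel's theorem,
\begin{equation}\label{eqn:base}
  [\tilde U(\lambda,\cdot)]_{\exp(3\tau_0ry_+)}+[\tilde n(\lambda,\cdot)]_{\exp(3\tau_0ry_+)}\lesssim\jb\xi^{-5}\quad\text{on }\cD.
\end{equation}
Call a function $\rho$ on $\cD$ \emph{admissible} if $\rho(\lambda)\le\rho(\lambda')+\rho(\lambda'')$ whenever $\lambda'$ lies on the contour \eqref{eqn:contour} for $\lambda$ and $\lambda''=\lambda-\lambda'$. On this contour $\beta'=\beta''$ and $\abs{\beta'}\le\abs\beta$.

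\emph{Step 1: the rates.} Let $\Gamma$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ near $0$, and supported in $[-\frac12,\frac12]$. For $\tau_0\le\tau\le\tau_1$ set
\[
  s_\tau=\tau_0+(\tau-\tau_0)\Gamma(\beta),\qquad
  d_\tau=s_\tau-\frac{\re\mu}{r},\qquad
  \rho_\tau=s_\tau r+\Psi(d_\tau),
\]
where $\Psi(d)=\Lambda d^2\Gamma(d/t_0)$. Put $t_*=\frac14\min(\tau_0,1-\tau_1)$. As $e\to0$, the function $\re\mu/r$ tends to its value on the real axis, uniformly for bounded $\xi$ and in $C^1$ away from $0$ and $\pm[\lambda_-,\lambda_+]$. It is large for large $\abs\xi$. By \eqref{eqn:mono} we may fix $e\le t_*$ so that, on $\{\abs{d_\tau}\le t_*\}$, the variable $\abs\xi$ stays in a compact subset of $(0,\lambda_-)\cup(\lambda_+,\infty)$ and $\abs{\grad d_\tau}$ is bounded below, uniformly in $\tau$.

We claim that for $\Lambda$ large and then $t_0$ small, there is $t_1>0$ such that for all $\tau$:
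\begin{enumerate}
\item[(i)] $\rho_\tau$ is subharmonic where $\abs{d_\tau}<2t_1$;
\item[(ii)] $s_\tau r\le\rho_\tau\le(s_\tau+t_*)r$ and $\dell_\tau\rho_\tau\ge\Gamma(\beta)r/2$;
\item[(iii)] $\rho_\tau-\re\mu$ has the sign of $d_\tau$, and modulus at least $r\abs{d_\tau}/2$;
\item[(iv)] $\rho_\tau$ is admissible.
\end{enumerate}
Where $d_\tau=0$ we have $\Delta\rho_\tau=\Delta(s_\tau r)+2\Lambda\abs{\grad d_\tau}^2$, which is at least $1$ for large $\Lambda$. This gives (i). The function $\Psi(d_\tau)\ge0$ vanishes for $\abs\xi\le\xi_0$, where $\xi_0>0$ is independent of $t_0\le t_*$, and it is $O(t_0)$ in $C^1$, as is $\Psi$. This gives (ii) and (iii). For (iv), assume $\abs{\xi'}\le\abs{\xi''}$. The function $s_\tau r$ satisfies the required inequality with a surplus of at least $\tau_0(r(\xi')+r(\xi'')-r(\xi))\ge0$. If $\abs{\xi''}\le\xi_0/2$, the term $\Psi$ plays no part. Otherwise strict concavity bounds the surplus below by a multiple of $\min(\abs{\xi'},1)$, while the values of $\Psi(d_\tau)$ at $\lambda$ and $\lambda''$ differ by $O(t_0\min(\abs{\xi'},1))$. The claim is proved.

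\emph{Step 2: the norms.} Suppose that $h(\lambda,y)\ge0$ is admissible for each $y$ and that $\abs{h_y}\le K$. Define
\[
  F_h^\sharp(\xi)=\sup_{\re\lambda=\xi}[\tilde F(\lambda,\cdot)]_{\exp h(\lambda,\cdot)},\qquad
  \n F_h=\n{\jb\xi F_h^\sharp}_{L^2(\R)}.
\]
Lemma~\ref{lem:conv} with $d=1$, applied for each $y$, and the Sobolev inequality in $y$ give $(FG)_h^\sharp\lesssim F_h^\sharp*G_h^\sharp$. Consequently, whenever $\n F_h$ is small,
\begin{equation}\label{eqn:alg2}
  \n{\cN(F)}_h+\sup\cN(F)_h^\sharp\lesssim\n F_h^2.
\end{equation}
Call $\tau$ \emph{good} if, for $h=\rho_\tau y_+$, the function $q_\tau=U_h^\sharp+n_h^\sharp+\jb\xi^{-5}$ is bounded and $\jb\xi q_\tau\in L^2$. By \eqref{eqn:base} and (ii), $2\tau_0$ is good. We will show that if $\tau\ge2\tau_0$ is good, then so is $\tau+\delta$, provided that $0<\delta\le\frac12\min(t_1,\tau_0)$ and $\tau+\delta\le\tau_1$. Since $\rho_\tau\ge\tau r$ on the real axis and $\tau_1$ is arbitrary, this will prove the lemma.

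\emph{Step 3: raising the rate.} Let $\rho^\pm=\rho_{\tau\pm\delta}$. For $Y\ge1$ and $T\ge0$ put
\[
  h=\rho^-y_++(\rho^+-\rho^-)\min\big((y-Y)_+,T\big).
\]
For each $y$ this is a combination of $\rho^-$ and $\rho^+$ with nonnegative coefficients, so it is admissible. Let $U^Y=\chi_1(y-Y)U$, where $\chi_1$ is smooth, vanishes on $(-\infty,-1]$, and equals $1$ on $[0,\infty)$. The quantity $\cX(T)=\n{U^Y}_h$ is finite and continuous in $T$. We estimate $[\tilde U^Y(\lambda,\cdot)]_{\exp h}$ in three regions. The constants, including $c_1>0$, do not depend on $Y$ or $T$.

Where $\Gamma(\beta)\le\tau_0/2$ we have $\rho^+\le2\tau_0r$, and \eqref{eqn:base} gives the bound $Cq_\tau\exp(-c_1rY)$.

Next suppose that $\Gamma(\beta)\ge\tau_0/2$ and $\abs{d_\tau}\ge t_1$. The points $(\lambda,k_2)$ with $\rho^-\le\im k_2\le\rho^+$ lie in a fixed subcone. By (ii) and (iii), their distance from $k_2=\pm i\mu$ is at least a fixed multiple of $r$. Since $\nu\to0$ as $\lambda\to0$ or $\abs k\to\infty$, the multiplier $M/(1-\nu^2)$ is holomorphic and uniformly bounded on these strips. Equation \eqref{eqn:system} holds on $\im k_2=\rho^-$ by analytic continuation, because $\tau$ is good. Split $\tilde n$ and $\tilde n_y$ at $y=Y+T$. Apply Plancherel's theorem on $\im k_2=\rho^-$ to the right-hand pieces, and on $\im k_2=\rho^+$ to the left-hand pieces. This yields
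\[
  [\tilde U(\lambda,\cdot)]_w\lesssim[\tilde n(\lambda,\cdot)]_w,\qquad
  w=\exp\big(\rho^-y+(\rho^+-\rho^-)\min(y-Y,T)\big).
\]
For $y\ge Y-1$ the weight $w$ is comparable to $\exp h$, and for $y\ge Y$ we have $n=\cN(U^Y)$. For $y\le Y$ we have $w\le\exp(\rho_\tau y-(\rho_\tau-\rho^-)Y)$, and $\rho_\tau-\rho^-\ge c_1r$ by (ii). Hence
\begin{equation}\label{eqn:pointwise}
  [\tilde U^Y(\lambda,\cdot)]_{\exp h}\lesssim q_\tau(\xi)\exp(-c_1r(\xi)Y)+\cN(U^Y)_h^\sharp(\xi).
\end{equation}

The remaining region $\{\Gamma(\beta)>\tau_0/2,\ \abs{d_\tau}<t_1\}$ is relatively compact in $\cD$. By (i), $h(\cdot,y)$ is subharmonic there. As $\tilde U^Y$ is holomorphic in $\lambda$, the function $[\tilde U^Y(\lambda,\cdot)]^2_{\exp h}$ is subharmonic too. It is therefore bounded by its maximum on the boundary of the region, where \eqref{eqn:pointwise} holds.

Combining these bounds with \eqref{eqn:alg2} and dominated convergence, we find
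\[
  \cX(T)\le o(1)+C\cX(T)^2\quad\text{as }Y\to\infty,
\]
uniformly in $T$, as long as $\cX(T)$ is small. When $T=0$ we have directly $(U^Y)_h^\sharp\lesssim q_\tau\exp(-c_1rY)$, so $\cX(0)=o(1)$. For a large fixed $Y$, continuity now shows that $\cX(T)$ stays small for all $T$. By \eqref{eqn:alg2} and \eqref{eqn:pointwise}, $(U^Y)_h^\sharp$ and $\cN(U^Y)_h^\sharp$ stay bounded. Letting $T\to\infty$, and using \eqref{eqn:base} for $y\le Y$, we conclude that $\tau+\delta$ is good.
\end{proof}

It remains to follow the arc to the origin, where it is tangent to $\dell\cC$ and the constants in Lemma~\ref{lem:wide} degenerate. Here we return to \eqref{eqn:surface}.

\begin{proof}[Proof of Theorem~\ref{thm:dipole}]
Apply Lemma~\ref{lem:thin} with $\theta$ small, and let $V$ consist of the components of $U_R$ corresponding to $\eta,\grad\eta,\grad^2\eta,\grad\psi$. Below, only constants written $C_R$ depend on $R$. Expanding $E$ in \eqref{eqn:A}, we see that each of $A$ and $\hat B$ has the form
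\begin{equation}\label{eqn:series}
  (\text{an entire function of }\zeta)+\sum_{\abs\alpha\ge2}c_\alpha(\kappa)\FT(V^\alpha),
\end{equation}
where the $c_\alpha$ are polynomials bounded by $C^{\abs\alpha}$ for $\abs\kappa\le1$.

From now on $k_1=\xi$ is real. For small $\xi>0$ there are convergent expansions
\begin{equation}\label{eqn:mu}
  \kappa_0=\frac{c^2}g\xi^2+\cdots,\qquad\mu=\xi-\frac{c^4}{2g^2}\xi^3+\cdots.
\end{equation}
Take $\gamma<a/4$ small and put $\check\xi=\min(\abs\xi,\gamma)$. Let $\rho(\xi)$ be the even function which equals $\mu(\xi)$ until $\mu$ first reaches $\gamma$, and equals $\gamma$ afterwards. Then $\rho\le\min(r,\gamma)$. For $\xi=\xi'+\xi''$ with $\abs{\xi'}\le\abs{\xi''}$ we have
\[
  \rho(\xi')+\rho(\xi'')-\rho(\xi)\gtrsim\check\xi'(\check\xi'')^2.
\]
Indeed, the left side is at least $\rho(\xi')$ if $\rho(\xi'')=\gamma$, and otherwise the inequality follows from \eqref{eqn:mu}. For $\frac14\le\tau\le1$, the weights
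\[
  w_\tau(\xi,y)=e^{\tau\rho(\xi)y_+}(1+\check\xi^3y_+)^{-2/3}
\]
consequently satisfy, for some $c_2>0$,
\begin{equation}\label{eqn:weights}
  e^{\tau\rho(\xi)y_+}\lesssim(\gamma/\check\xi')^{2/3}e^{-c_2(\check\xi')^3y_+}\,w_\tau(\xi',y)\,w_\tau(\xi'',y).
\end{equation}
Set $v_F(\xi)=[\tilde F(\xi,\cdot)]_{w_\tau}$ and $\abs F_\tau=\int v_F\,d\xi+\gamma\sup v_F$. Since $\int(\gamma/\check\xi)^{2/3}v_F\,d\xi\lesssim\abs F_\tau$, inequality \eqref{eqn:weights} gives
\begin{equation}\label{eqn:alg3}
  \abs{FG}_\tau+\gamma\sup_\xi\int e^{\tau\rho(\xi)y_+}\abs{\widetilde{FG}(\xi,y)}\,dy\lesssim\abs F_\tau\abs G_\tau,
\end{equation}
uniformly in $\gamma$ and $\tau$. By the exponential factor in \eqref{eqn:weights} and dominated convergence, the part of this integral over $y>T$ tends to zero as $T\to\infty$, uniformly in $\xi$.

We claim that $\abs V_1$ is small. By Lemma~\ref{lem:wide}, $\abs V_\tau$ is finite for $\tau<1$. It is log-convex in $\tau$, and so continuous there. Lemma~\ref{lem:thin} shows that $\abs V_{1/4}\le C\theta+C_R\gamma$. It gives the same bound for the contribution of $\abs\xi\ge3\gamma$ to any $\abs V_\tau$.

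Suppose that $\abs V_\tau$ is small, and consider $k=(\xi,k_2)$ with $\abs\xi,\abs{\re k_2}\le3\gamma$ and $0\le\im k_2\le\tau\rho(\xi)$. By \eqref{eqn:alg3} the series \eqref{eqn:series} converge uniformly on this set. Thus \eqref{eqn:surface} holds there by analytic continuation in $k_2$, with
\[
  \abs A+\abs{\hat B}\le\mathcal A:=C_R+C\gamma^{-1}\abs V_\tau^2.
\]
Let $d=\abs{k_2-i\mu}$. We have $\abs m\gtrsim\abs{\kappa-\kappa_0}$ and $\abs{\kappa^2-\kappa_0^2}=\abs{k_2^2+\mu^2}\gtrsim d\abs k$. Also $\abs{\kappa+\kappa_0}\le\abs{\kappa^2-\kappa_0^2}^{1/2}+2\kappa_0$ and $\abs k\lesssim\abs\xi+d$. Therefore
\[
  \frac{\abs k^2}{\abs m}\lesssim\frac{\abs k^{3/2}}{d^{1/2}}+\frac{\xi^2\abs k}d\lesssim1+\frac{\abs\xi^3}d,\qquad
  \frac{\abs\kappa}{\abs m}\lesssim1+\frac{\abs k^2}{\abs m}.
\]
As $U-U_R\in C_c^\infty$, it follows from \eqref{eqn:surface}, after increasing $C_R$, that $\abs{\hat V(k)}\lesssim\mathcal A(1+\abs\xi^3/d)$. For $\abs{\re k_2}\ge3\gamma$ we use Lemma~\ref{lem:thin} instead. Plancherel's theorem then gives
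\[
  [\tilde V(\xi,\cdot)]_{\exp((\tau\rho-t)y)}\lesssim\mathcal A\,(1+\abs\xi^3t^{-1/2})
  \qquad\text{for }\abs\xi\le3\gamma,\ 0<t\le\tau\rho(\xi).
\]
Take $t=\tau\rho$ on $y<0$, and $t=2^{-j}\check\xi^3$ on the interval $2^j\le1+\check\xi^3y<2^{j+1}$, $j\ge0$. Since $\sum2^{j/2-2j/3}<\infty$, we obtain $v_V(\xi)\lesssim\mathcal A$ for $\abs\xi\le3\gamma$. Altogether,
\[
  \abs V_\tau\le C\theta+C_R\gamma+C\abs V_\tau^2 .
\]
Choose first $\theta$ and then $\gamma$ small. By continuity $\abs V_\tau$ stays small for all $\tau<1$, and the claim follows by monotone convergence.

It follows that \eqref{eqn:surface} and \eqref{eqn:series} hold up to the point $k(\xi)=(\xi,i\mu(\xi))$ for small $\xi>0$. Since $\mu(\xi)<r(\xi)$, Lemma~\ref{lem:wide} shows that $\hat\eta(\xi,\cdot)$ is holomorphic at this point. On the other hand $m$ vanishes there. The first equation in \eqref{eqn:surface} thus becomes
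\begin{equation}\label{eqn:pole}
  ic\xi\,(-i\xi A_1+\mu A_2+\kappa_0A_3)+\kappa_0\hat B=0\quad\text{at }k(\xi).
\end{equation}
For $\abs\alpha\ge2$ we have $V^\alpha\in L^1(\R^2)$. Together with the uniform smallness of the tails in \eqref{eqn:alg3}, this shows that $\FT(V^\alpha)(k(\xi))\to\FT(V^\alpha)(0)$ as $\xi\to0$. The series \eqref{eqn:series} converge uniformly, so $A(k(\xi))\to A(0)$ and $\hat B(k(\xi))\to\hat B(0)$. Dividing \eqref{eqn:pole} by $\xi^2$ and using \eqref{eqn:mu} and \eqref{eqn:p}, we arrive at
\[
  0=cA_1(0)+icA_2(0)+\frac{c^2}g\hat B(0)=2\pi c\,(p_1+ip_2).
\]
As $p$ is real, $p=0$.
\end{proof}

\section{Integral identities}\label{sec:identities}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Integrate $B=g\eta-\sigma\Delta\eta-c\psi_x$ over $\abs X<R$. The boundary terms are $O(R^{-\varepsilon})$ and $B\in L^1$, so $\int_{\abs X<R}\eta\,dX\to\hat B(0)/g$. Hence $D$ exists and
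\[
  D=-\frac{\hat B(0)}g-\int(\one_\Omega-\one_{z<\eta})\,d\bx .
\]
Since $\int\eta\psi_x\,dX=-\int\psi\eta_x\,dX=\int_{\dell\Omega}\chi\varphi N_1\,dS$, setting $k=0$ in \eqref{eqn:A} gives
\[
  A_1(0)=c\int(\one_\Omega-\one_{z<\eta})\,d\bx-\int_{\dell\Omega}\varphi N_1\,dS .
\]
Now \eqref{eqn:energy} follows from \eqref{eqn:p} and \eqref{eqn:green}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ship}]
We first check Archimedes' principle, $W=gD$. The vector field
\[
  \mathbf A=\big(c\varphi_x-\tfrac12\abs{\grad\varphi}^2\big)e_3+\varphi_z(\grad\varphi-ce_1)
\]
is divergence free, and $\mathbf A\cdot N=(P+gz)N_3$ on $\dell\Omega$ by \eqref{eqn:kinematic}. Let $\Gamma_R=\Gamma(\abs X/R)\Gamma(z/R)$, with $\Gamma$ as in the proof of Lemma~\ref{lem:wide}. Then
\[
  \int_{\dell\Omega}\Gamma_R(P+gz)N_3\,dS=\int_\Omega\mathbf A\cdot\grad\Gamma_R\,d\bx .
\]
The quadratic terms on the right tend to zero as $R\to\infty$, because $\grad\varphi\in L^2$. The linear terms equal
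\[
  c\int_{\dell\Omega}\varphi\,(N_1\dell_z\Gamma_R-N_3\dell_x\Gamma_R)\,dS=O(R^{-\varepsilon}).
\]
On the left, $\int\Gamma_RzN_3\,dS\to-D$ by the divergence theorem. On $S$ we have $PN_3=-\sigma\Delta_Sz$, so integration by parts gives
\[
  \int_S\Gamma_RPN_3\,dS=-\sigma\int_{\dell S}N_3^S\,ds+O(R^{-\varepsilon}).
\]
Thus $W=gD$, and the formula for $W$ follows from Theorems~\ref{thm:dipole} and~\ref{thm:energy}.

If $W\ge0$, then $\grad\varphi\equiv0$, and so $\varphi\equiv0$. By \eqref{eqn:kinematic}, $N_1=0$ almost everywhere, which means that $\one_\Omega$ does not depend on $x$. Since $\eta\to0$, we conclude that $\Omega=\{z<0\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solitary}]
If $c>\cmin$, apply Corollary~\ref{cor:ship} with $\Sigma$ and $\dell S$ empty, so that $W=0$.
\end{proof}

\appendix
\section{}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:system}]
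For $z<0$ let $\phi(X,z)=(\chi\varphi)(X,z+\eta(X))$ and $\Phi=(\Phi',\Phi_3)=\grad\phi$. We regard $\Phi$ as a function of $X$ with values in $L^2(dz)$. Changing variables in the weak form of \eqref{eqn:laplace}--\eqref{eqn:kinematic}, we find
\begin{equation}\label{eqn:weak}
  \int_{z<0}(\Phi+J)\cdot\grad v\,d\bx=-c\int_{z=0}\eta_xv\,dX
\end{equation}
for all test functions $v$, where
\[
  J=\big(-\Phi_3\grad\eta,\ \abs{\grad\eta}^2\Phi_3-\grad\eta\cdot\Phi'\big)+J_0
\]
and $J_0$ is smooth with compact support in $\{z\le0\}$. To see that such a $J_0$ exists, note that the error made in omitting it is given by smooth, compactly supported densities in $\{z\le0\}$ and on $\{z=0\}$. This error vanishes when $v=1$ on a sufficiently large ball. Indeed, in the original variables it then equals $c\int(\one_\Omega-\one_{z<\eta})v_x\,d\bx=0$. The densities thus have total integral zero, and the error can be written as $-\int J_0\cdot\grad v$.

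Set
\[
  U=(\eta,\grad\eta,\grad^2\eta,\grad\psi,\Phi,\grad_X\Phi),\qquad n=(B,J,\grad_XJ).
\]
Then $n=\cN(U)+f$ with $\cN$ and $f$ as claimed. All derivatives of $U$ are in $L^2$. Near the surface this follows from the pointwise decay, and further down from \eqref{eqn:green} and interior estimates for harmonic functions.

After a Fourier transform, \eqref{eqn:weak} becomes
\[
  \int_{-\infty}^0(\kappa^2\hat\phi v+\hat\phi_zv_z)\,dz=-ick_1\hat\eta\,v(0)-\int_{-\infty}^0\hat J\cdot(-ikv,v_z)\,dz .
\]
This problem is coercive for every $k\in\cC$, because $\re\kappa^2>0$. Its solution operator is holomorphic in $k$, and on subcones $\n{\hat\Phi}\lesssim\n{\hat J}+\abs k^{1/2}\abs{\hat\eta}$. The choice $v=e^{\kappa z}$ gives
\[
  \kappa\hat\psi=-ick_1\hat\eta-I,\qquad I=\int_{-\infty}^0e^{\kappa z}\zeta\cdot\hat J\,dz=O(\abs k^{1/2}\n{\hat J}).
\]
With the definition of $B$ this implies
\[
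  (g+\sigma\kappa^2)(1-\nu^2)\hat\eta=\hat B-ick_1I/\kappa .
\]
In these formulas we substitute $\hat J=(\hat J-ik\cdot\FT\grad_XJ)/(1+\kappa^2)$, which is $O(\abs{\hat n}/\jb k)$. They then express every component of $(1-\nu^2)\hat U$ as a holomorphic operator, bounded on subcones, applied to $\hat n$. This proves \eqref{eqn:system}.

Every term of $\cN(U)$ contains a derivative of $\eta$ or $\psi$ as a factor, so $\abs{\cN(U)}\lesssim\jb X^{-1-\varepsilon}\abs U$. Suppose that $\jb X^sU\in L^2$ for some $s\ge0$. Then $\hat n\in H^{s+1+\varepsilon}$. In particular $M\hat n$ is continuous near $Z$, and it must vanish on $Z$ because $\hat U\in L^2$. Dividing an $H^{t+1}$ function which vanishes on a smooth curve by a defining function of that curve gives locally an $H^t$ function, for $t\ge0$. This is a consequence of Hardy's inequality; compare \cite{agmon}. Hence $\hat U\in H^{s+\varepsilon}$ near $Z$. Away from $Z$ the multiplier $M/(1-\nu^2)$ is bounded, and its gradient is $O(1/\abs k)$ by Cauchy's estimate. By Hardy's inequality it preserves $H^t(\R^2)$ for $0\le t<1$. So $\jb X^tU\in L^2$ for all $t\le s+\varepsilon$ with $t<1$. Starting from $s=0$, we reach every exponent below $1$. Interpolation with the unweighted bounds gives the same conclusion for the derivatives.
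\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
Write $\varrho'=\varrho_\omega(\xi')$ and $\varrho''=\varrho_\omega(\xi-\xi')$. On the contour \eqref{eqn:contour},
\[
  \frac{\abs{\im k'}}{\varrho'}=\frac{\abs{\im(k-k')}}{\varrho''}=\frac t{\varrho'+\varrho''}\le\frac t{\varrho_\omega(\xi)}<1 .
\]
So, apart from the points $k'=0$ and $k'=k$, both $k'$ and $k-k'$ lie in $\cU$. Their distances from $\dell\cU$ are at least a $k$-dependent multiple of $\min(\abs{\xi'},1)$ and $\min(\abs{\xi-\xi'},1)$ respectively. The Jacobian is $1+it\omega\cdot\grad(\varrho'/(\varrho'+\varrho''))$, whose modulus is at most $1+t/(\varrho'+\varrho'')\le2$. For real $k$ the integral is the usual convolution.

To see that the integral is holomorphic near a point $k^0$, let $k'(\xi')$ be the contour for $k^0$. Choose $\vartheta\in C_c^\infty(\R^d)$ equal to $0$ near the origin and to $1$ near $\re k^0$. For $k$ close to $k^0$, the integral over the contour $k'(\xi')+\vartheta(\xi')(k-k^0)$ is holomorphic in $k$, by differentiation under the integral sign. By the distance bounds above, this contour can be deformed into the contour for $k$ within the domain of the integrand, keeping $0$ and $k$ fixed and moving only imaginary parts near infinity. Stokes' theorem shows that the two integrals agree. The points $0$ and $k$ contribute nothing because $F$ and $G$ are bounded, and infinity contributes nothing because $F^\sharp(\cdot)G^\sharp(\xi-\cdot)\in L^1$.
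\end{proof}

\begin{thebibliography}{99}

\bibitem{afm} M.~J. Ablowitz, A.~S. Fokas and Z.~H. Musslimani, \emph{On a new non-local formulation of water waves}, J. Fluid Mech. 562 (2006).

\bibitem{agmon} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 2 (1975).

\bibitem{bgw} B. Buffoni, M.~D. Groves and E. Wahl\'en, \emph{Fully localised three-dimensional gravity-capillary solitary waves on water of infinite depth}, J. Math. Fluid Mech. 24 (2022).

\bibitem{craig} W. Craig, \emph{Non-existence of solitary water waves in three dimensions}, Phil. Trans. R. Soc. Lond. A 360 (2002).

\bibitem{gravejat} P. Gravejat, \emph{A non-existence result for supersonic travelling waves in the Gross--Pitaevskii equation}, Comm. Math. Phys. 243 (2003).

\bibitem{hormander} L. H\"ormander, \emph{Lower bounds at infinity for solutions of differential equations with constant coefficients}, Israel J. Math. 16 (1973).

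\bibitem{hur} V.~M. Hur, \emph{No solitary waves exist on 2D deep water}, Nonlinearity 25 (2012).

\bibitem{iptt} M. Ifrim, B. Pineau, D. Tataru and M.~A. Taylor, \emph{No pure capillary solitary waves exist in 2D finite depth}, arXiv:2104.07845.

\bibitem{it} M. Ifrim and D. Tataru, \emph{No solitary waves in 2-d gravity and capillary waves in deep water}, arXiv:1808.07916.

\bibitem{ka} B. Kim and T.~R. Akylas, \emph{On gravity-capillary lumps}, J. Fluid Mech. 540 (2005).

\bibitem{kostyukov} A.~A. Kostyukov, \emph{Theory of ship waves and wave resistance}, Effective Communications, Iowa City, 1968.

\bibitem{klw} V. Kozlov, E. Lokharu and M.~H. Wheeler, \emph{Nonexistence of subcritical solitary waves}, Arch. Ration. Mech. Anal. 241 (2021).

\bibitem{ln} E. Lokharu and D. Nilsson, \emph{Nonexistence of fully localized three-dimensional solitary gravity waves}, arXiv:2612.05401.

\bibitem{pvc} E.~I. P\u{a}r\u{a}u, J.-M. Vanden-Broeck and M.~J. Cooker, \emph{Nonlinear three-dimensional gravity-capillary solitary waves}, J. Fluid Mech. 536 (2005).

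\bibitem{rdg} E. Rapha\"el and P.-G. de Gennes, \emph{Capillary gravity waves caused by a moving disturbance: wave resistance}, Phys. Rev. E 53 (1996).

\bibitem{taylor} G.~I. Taylor, \emph{The energy of a body moving in an infinite fluid, with an application to airships}, Proc. R. Soc. Lond. A 120 (1928).

\bibitem{tcv} P.~H. Trinh, S.~J. Chapman and J.-M. Vanden-Broeck, \emph{Do waveless ships exist? Results for single-cornered hulls}, J. Fluid Mech. 685 (2011).

\bibitem{wehausen} J.~V. Wehausen, \emph{The wave resistance of ships}, Adv. Appl. Mech. 13 (1973).

\bibitem{wheeler} M.~H. Wheeler, \emph{Integral and asymptotic properties of solitary waves in deep water}, arXiv:1604.01092.

\end{thebibliography}

\end{document}
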